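\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\ot}{\otimes}
\newcommand{\B}{\mathcal B}
\newcommand{\C}{\mathbb C}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\GK}{GKdim}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}

\numberwithin{equation}{section}
\newtheorem{thmintro}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{mlemma}[theorem]{Main Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

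\begin{document}

\title{Artin--Schelter regular Nichols algebras over groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We decide when a complex Nichols algebra over a group is regular in the sense of Artin and Schelter. Over a finite group only quantum affine spaces occur, even if no growth condition is imposed. Over an arbitrary group, a Nichols algebra of finite Gelfand--Kirillov dimension is regular exactly when it is a domain, and then its support is commutative.
\end{abstract}

\maketitle

\section*{Introduction}

{\bf 1.} A connected graded complex algebra $A$ is called \emph{regular} if it has finite global dimension $d$, and $\Ext^i_A(\C,A)$ is zero for $i\ne d$ and one-dimensional for $i=d$. It is \emph{AS-regular} if moreover its Gelfand--Kirillov dimension $\GK A$ is finite \cite{ArS}. The last condition is not automatic \cite{Z}.

The simplest examples are the quantum affine spaces, with generators $x_1,\dots,x_r$ and relations $x_ix_j=q_{ij}x_jx_i$, where
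\begin{equation}\label{qas}
q_{ii}=1,\qquad q_{ij}q_{ji}=1\qquad\text{for all } i,j.
\end{equation}
Another example is the positive part $U_q^+(\mathfrak g)$ of the quantized enveloping algebra of a semisimple Lie algebra, when $q$ is not a root of unity.

\medbreak{\bf 2.} Both examples are Nichols algebras $\B(V)$ of Yetter--Drinfeld modules $V$ over groups. Andruskiewitsch asked in \cite{A}:
\begin{center}
\emph{When is a Nichols algebra AS-regular?}
\end{center}
He treated braidings of Hecke type. Nichols algebras of finite Cartan type with generic parameters are AS-regular \cite{YZ}. More generally, braidings of diagonal type can be handled by PBW bases, and those with $\GK\B(V)<\infty$ are known \cite{AGI}. Further domains of finite Gelfand--Kirillov dimension over abelian groups were found in \cite{AAH}. The related question of noetherianity is discussed in \cite{AHV}.

Over a non-abelian group no such PBW basis is available in general. There is one evident obstruction to regularity. Let $\theta_V$ be the automorphism of $V$ acting as $g$ on the component $V_g$ of degree $g$. If $\B(V)$ is regular, then
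\begin{equation}\label{R}
\text{no eigenvalue of $\theta_V$ is a root of unity different from $1$,}\tag{R}
\end{equation}
because such an eigenvalue produces a nilpotent generator. But \eqref{R} holds, for instance, for the permutation module on any conjugacy class of a finite group.

\medbreak{\bf 3.} We answer the question for Nichols algebras over groups. For finite groups no hypothesis on the growth is needed.

\begin{thmintro}\label{thm:finite}
Let $V$ be a finite-dimensional complex Yetter--Drinfeld module over a finite group. The following are equivalent.
\begin{enumerate}
\item[(a)] $\B(V)$ is regular.
\item[(b)] $\B(V)$ is noetherian of finite global dimension.
\item[(c)] The cohomology ring $\Ext^\bullet_{\B(V)}(\C,\C)$ is finite-dimensional.
\item[(d)] $V$ is of diagonal type and its braiding matrix satisfies \eqref{qas}, so that $\B(V)$ is a quantum affine space.
\end{enumerate}
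\end{thmintro}

\begin{thmintro}\label{thm:general}
Let $V$ be a finite-dimensional complex Yetter--Drinfeld module over any group, with $\GK\B(V)<\infty$. The following are equivalent.
\begin{enumerate}
\item[(a)] $\B(V)$ is AS-regular.
\item[(b)] $\B(V)$ has finite global dimension.
\item[(c)] $\B(V)$ is a domain.
\item[(d)] $V$ satisfies \eqref{R}.
\end{enumerate}
If they hold, then $\B(V)$ is noetherian and the support of $V$ generates an abelian group.
\end{thmintro}

For semisimple $V$ this leads to an explicit list, see Corollary \ref{cor:list}.

\medbreak{\bf 4.} The proofs have two ingredients. The first is Proposition \ref{prop:central}: if $\GK\B(V)<\infty$, then the degree of a non-nilpotent eigenvector of $\theta_V$ commutes with the whole support. After reduction modulo a suitable prime, infinitely many powers of such a vector become primitive, and we count their commutators. Reduction modulo primes was applied to finite-dimensional Nichols algebras by Heckenberger, Meir and Vendramin \cite{HMV}. Bounding growth by products of iterated commutators is an idea of Rosso \cite{Ro}.

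The second ingredient excludes exponential growth in Theorem \ref{thm:finite}. It must use both the finiteness of the group and the Nichols property, since a tensor algebra has finite-dimensional cohomology, and is a Nichols algebra for generic braidings. We rely on the theorem of Kapranov and Schechtman \cite{KS} relating $\Tor^{\B(V)}$ to intersection cohomology; see \cite{ETW,C} for its connection with Hurwitz spaces. Together with the hard Lefschetz theorem, it allows us to compute a weighted Euler characteristic of $\Tor^{\B(V)}$ from the ordinary one (Main Lemma \ref{main}). The stratification argument resembles the computation of equivariant Euler characteristics of genus zero moduli spaces \cite{Ge}.

\medbreak{\bf 5.} The question of \cite{A} remains open over general Hopf algebras. We also do not decide whether finite global dimension alone suffices in Theorem \ref{thm:finite}.

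\medbreak{\bf 6.} Section \ref{sec:prel} recalls known facts. The two ingredients are established in Sections \ref{sec:modp} and \ref{sec:euler}, which are independent of each other. Section \ref{sec:appl} contains the proofs of the theorems.

\section{Preliminaries}\label{sec:prel}

\subsection{Yetter--Drinfeld modules}

Our general reference is \cite{HS}. A Yetter--Drinfeld module over a group $G$ is a $G$-module with a grading $X=\oplus_{g\in G}X_g$ such that $h\cdot X_g=X_{hgh^{-1}}$. Its support is $\supp X=\{g\mid X_g\neq0\}$. For $x\in X_g$, the braiding and the twist are
\[
c(x\ot y)=g\cdot y\ot x,\qquad \theta_X(x)=g\cdot x .
\]
The twist is a natural automorphism. By Schur's lemma it is diagonalizable when $X$ is finite-dimensional and semisimple. The full twist of the braid group $\mathbb B_k$ acts on $X_1\ot\dots\ot X_k$ as
\begin{equation}\label{fulltwist}
\theta_{X_1\ot\dots\ot X_k}\circ(\theta_{X_1}\ot\dots\ot\theta_{X_k})^{-1}.
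\end{equation}
We say that $X$ is of diagonal type, with braiding matrix $(q_{ij})$, if it has a basis $(x_i)$ with $c(x_i\ot x_j)=q_{ij}x_j\ot x_i$.

Throughout, $V$ is a finite-dimensional complex Yetter--Drinfeld module over $G$.

\subsection{Nichols algebras}\label{ss:nichols}

The algebra $\B(V)=\oplus_n\B^n(V)$ depends only on the braided vector space $(V,c)$, and does so functorially. If $c(x\ot x)=q\,x\ot x$, then $\B(\C x)=\C[x]/(x^N)$ when $q$ has finite order $N>1$, and $\B(\C x)=\C[x]$ otherwise. If $c^2=\id$ on $U\ot U'$, then $\B(U\oplus U')$ is the braided tensor product of $\B(U)$ and $\B(U')$ \cite{Gr}.

A pre-Nichols algebra of $U$ is a connected graded braided Hopf algebra generated by its component $U$ of degree one. It projects onto $\B(U)$. Write $\cP(R)$ for the space of primitive elements of $R$. Pre-Nichols algebras will arise in two standard ways, see \cite{AAH,HS}.
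\begin{enumerate}
\item[(F1)] A composition series of $V$ induces a filtration of $\B(V)$, and $\gr\B(V)$ is a pre-Nichols algebra of $\gr V$.
\item[(F2)] Let $R$ be a pre-Nichols algebra and let $U\subset\cP(R)$ be a graded Yetter--Drinfeld submodule containing $R^1$. Filter $R$ by the powers of $\C+U$. Then $\gr R$ is a pre-Nichols algebra of $U$.
\end{enumerate}
In both cases the associated graded algebra inherits the original grading, with the same Hilbert series.

\begin{theorem}\label{thm:known}
Let $U$ be finite-dimensional of diagonal type.
\begin{enumerate}
\item[(i)] \cite{Ro} If $\GK\B(U)<\infty$ and $q_{ii}$ is not a root of unity, then for every $j\ne i$ there is an integer $a_{ij}\le0$ with $q_{ij}q_{ji}=q_{ii}^{a_{ij}}$.
\item[(ii)] \cite{Ro,H,AA} Suppose that no $q_{ii}$ is a root of unity. Then $\GK\B(U)<\infty$ if and only if $q_{ij}q_{ji}=q_{ii}^{a_{ij}}$ for a Cartan matrix $(a_{ij})$ of finite type.
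\item[(iii)] \cite{YZ} When the conditions in (ii) hold, $\B(U)$ is a noetherian AS-regular domain.
\end{enumerate}
\end{theorem}

In the situation of (iii) we say that $U$ is of \emph{generic finite Cartan type}.

\subsection{Regular algebras}\label{ss:regular}

Over a regular algebra the trivial module has a finite resolution by finitely generated free modules \cite[Prop.~3.1]{SZ}.

Let $A$ be a connected graded algebra with an algebra filtration by graded subspaces, finite in each degree. If $\gr A$ is a noetherian regular domain, then so is $A$. For regularity, one lifts the minimal resolution of $\C$ to $A$ and applies the spectral sequence of the filtered dual complex.

\begin{lemma}\label{lem:R}
If $\B(V)$ is a domain or has finite global dimension, then $V$ satisfies \eqref{R}.
\end{lemma}

\begin{proof}
Otherwise an eigenvector $x\in V_g$ of $g$ generates a subalgebra $D\simeq\C[x]/(x^N)$ with $N>1$, so $\B(V)$ is not a domain. The pointed Hopf algebra $\B(V)\#\C G$ is free over its Hopf subalgebra $D\#\C\langle g\rangle$ \cite{Ra}, hence over $D$. Thus its direct summand $\B(V)$ is a projective $D$-module. Since $\C$ has infinite projective dimension over $D$, the same is true over $\B(V)$.
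\end{proof}

\section{Reduction modulo a prime}\label{sec:modp}

\subsection{Products of commutators}

Let $R=\oplus_nR^n$ be a connected graded bialgebra in the category of Yetter--Drinfeld modules over $G$, over any field. For $a\in\cP(R)$ of degree $g\in G$ put $\ad a(b)=ab-(g\cdot b)a$.

\begin{lemma}\label{lem:count}
Let $y\in R^1$, and let $X_i\in R^{d_i}$ be primitive, where $1<d_1<\dots<d_{2s}$. Assume that these elements are $G$-homogeneous. Put $w_j=(\id-c^2)(X_j\ot y)$ and suppose that
\begin{equation}\label{nonzero}
w_{ij}:=(\id-c^2)(X_i\ot w_j)\neq0\qquad\text{for } 1\le i\le s<j\le 2s,
\end{equation}
where now $c^2$ is the double braiding of $R$ with $R\ot R$. Then $\dim R^n\ge s!$ for $n=s+d_1+\dots+d_{2s}$.
\end{lemma}

\begin{proof}
Let $\delta_k=(\id-\varepsilon)^{\ot k}\Delta^{k-1}$. For $a\in\cP(R)^k$ and $b\in\cP(R)^l$ one has
\begin{equation}\label{shuffle}
\delta_{k+l}(ab)=\delta_k(a)*\delta_l(b),
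\end{equation}
where $*$ is the quantum shuffle product. In particular, if $a$ is primitive of degree $g$ and $\beta=\delta_l(b)$, then
\[
\delta_{l+1}(\ad a(b))=a*\beta-(g\cdot\beta)*a .
\]
The two shuffles which put $a$ in the last place cancel. The two which put it in the first place contribute $(\id-c^2)(a\ot\beta)$. Hence $\delta_2(\ad X_j(y))=w_j$, and $z_{ij}=\ad X_i(\ad X_j(y))$ satisfies
\[
\delta_3(z_{ij})\in w_{ij}+R^{d_j}\ot R^{d_i}\ot R^1,\qquad w_{ij}\in R^{d_i}\ot R^{d_j}\ot R^1 .
\]

For a bijection $\sigma:\{1,\dots,s\}\to\{s+1,\dots,2s\}$ let
$z_\sigma=z_{1,\sigma(1)}\cdots z_{s,\sigma(s)}\in R^n$.
By \eqref{shuffle}, $\delta_{3s}(z_\sigma)$ is a sum of shuffles of $s$ blocks of length three, each ending with its factor of degree one. Given another bijection $\rho$, consider the component of degree
\[
(d_1,d_{\rho(1)},1,\ d_2,d_{\rho(2)},1,\ \dots,\ d_s,d_{\rho(s)},1).
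\]
The factor in the third place ends a block, so that this block fills the first three places. As the $d_i$ are distinct, it is the first block and $\sigma(1)=\rho(1)$. Continuing in this way, we see that the component vanishes for $\rho\ne\sigma$. For $\rho=\sigma$ it equals $w_{1,\sigma(1)}\ot\dots\ot w_{s,\sigma(s)}\ne0$. Thus the $z_\sigma$ are linearly independent.
\end{proof}

\subsection{Non-nilpotent generators}

Part (ii) of the next result is known \cite{AAH}; it comes out of the proof of (i).

\begin{prop}\label{prop:central}
Assume that $\theta_V$ is diagonalizable and $\GK\B(V)<\infty$. Let $0\neq x\in V_g$ with $g\cdot x=qx$, where $q=1$ or $q$ is not a root of unity. Let $0\neq y\in V_h$.
\begin{enumerate}
\item[(i)] The elements $g$ and $h$ commute.
\item[(ii)] If $q=1$, $h\cdot x=q'x$ and $g\cdot y=q''y$, then $q'q''=1$.
\end{enumerate}
\end{prop}

\begin{proof}
We may assume that $\supp V$ generates $G$. Suppose that one of the statements fails. In case (i), let $e>1$ be the least positive integer such that $g^e$ commutes with $h$. It exists because $g$ permutes the finite set $\supp V$.

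\emph{Step 1. Choice of a prime.}
Fix a basis of $V$ which consists of homogeneous eigenvectors of $\theta_V$ and contains $x$. Let $O\subset\C$ be a finitely generated ring containing the matrix entries of the elements of $G$, the coordinates of $y$, and the inverse of one of these coordinates. Enlarge $O$ so that it contains $e^{-1}$ in case (i), $(q'q''-1)^{-1}$ in case (ii), and $(q-1)^{-1}$ if $q\ne1$.

If $q=1$, put $N=1$ and take any maximal ideal $\mathfrak m$ of $O$. Let $q\neq1$. The equation $u+v=1$ has only finitely many solutions in units of $O$ \cite{L}. Hence there is a prime $N$, not dividing $e$, for which $1-q^N$ is not a unit. Take a maximal ideal $\mathfrak m$ containing $1-q^N$. In both cases $O/\mathfrak m$ is a finite field, say of characteristic $p$, in which $q$ has order $N$.

\emph{Step 2. The reduction.}
Let $\cO\subset\C$ be a valuation ring of $\C$ dominating $O_{\mathfrak m}$, with residue field $\mathbb F$. Let $\B_\cO$ be the $\cO$-subalgebra of $\B(V)$ generated by our basis. Its homogeneous components are finitely generated and torsion-free, hence free. It is stable under $G$ and under the comultiplication. Therefore $R=\B_\cO\ot_\cO\mathbb F$ is a graded braided bialgebra with
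\[
\dim_{\mathbb F}R^n=\dim\B^n(V)\qquad\text{for all } n.
\]

The projection $V\to\C x$ along the other basis vectors kills $V_k$ for $k\ne g$ and commutes with $g$. So it is a morphism of braided vector spaces. The induced algebra map $\B(V)\to\C[x]$ sends $\B_\cO$ onto $\cO[x]$. Thus no power of $x$ vanishes in $R$. By the quantum binomial formula, the elements
\[
X_i=x^{d_i}\in R,\qquad d_i=Np^i,\quad i\ge1,
\]
are primitive.

\emph{Step 3. Verification of \eqref{nonzero}.}
In case (i) each $d_i$ is prime to $e$, so $g^{d_i}$ does not commute with $h$. The second tensor factor of $c^2(X_j\ot y)$ has degree $g^{d_j}hg^{-d_j}\ne h$, whence $w_j\neq0$. Now $w_j$ has degree $g^{d_j}h$, which does not commute with $g^{d_i}$. The same argument gives $w_{ij}\ne0$. In case (ii),
\[
w_{ij}=(1-q'q'')^{p^i+p^j}\,X_i\ot X_j\ot y\neq0 .
\]

By Lemma \ref{lem:count}, for every $s$ there is $n\le s+2Np^{2s}$ with $\dim\B^n(V)\ge s!$. This contradicts $\GK\B(V)<\infty$.
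\end{proof}

\section{A weighted Euler characteristic}\label{sec:euler}

In this section $G$ is finite, and $\cC$ is the semisimple category of finite-dimensional complex Yetter--Drinfeld modules over $G$.

\subsection{The Grothendieck ring}\label{ss:K}

We replace $G$ by its product with a finite cyclic group, whose generator acts on $V$ as $\theta_V$. This does not change the braiding. So we may assume that a central element $\kappa\in G$ acts on $V$ as $\theta_V$. Put $\omega_X=\kappa^{-1}\theta_X$ for $X\in\cC$. Then $\omega_V=\id$, and \eqref{fulltwist} remains valid with $\omega$ in place of $\theta$. Let
\[
I(X)=(X_1)^G
\]
be the space of invariants of degree $1\in G$. Note that $\omega_X$ is the identity on $I(X)$.

Let $K$ be the complexified Grothendieck ring of $\cC$. It is commutative, and duality gives it an antilinear involution. The linear form $\lambda([X])=\dim I(X)$ satisfies $\lambda(aa^*)>0$ for $a\neq0$. Hence $K$ is a product of copies of $\C$, and
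\begin{equation}\label{weights}
\lambda=\sum_\psi w_\psi\,\psi\qquad\text{with all } w_\psi>0,
\end{equation}
where $\psi$ runs over the algebra maps $K\to\C$. One of these is $\dim$.

We also use finite-dimensional $\mathbb Z$-graded objects of $\cC$. Their braiding includes the Koszul sign. Their classes in $K$, and traces on them, are alternating sums.

Let $\Tor_{i,n}\in\cC$ be the component of degree $n$ of $\Tor_i^{\B(V)}(\C,\C)$. Define
\begin{gather*}
E_n=\bigoplus_i\Tor_{i,n}[i],\qquad T(t)=\sum_{n\ge0}[E_n]\,t^n\in K[[t]],\\
W(t)=\sum_nW_nt^n,\qquad W_n=\sum_i(-1)^i\,i\,\dim I(\Tor_{i,n}).
\end{gather*}
The bar complex shows that
\begin{equation}\label{inverse}
T(t)\sum_{n}[\B^n(V)]\,t^n=1 .
\end{equation}

\subsection{Intersection complexes}

Let $\Sym^n$ be the space of effective divisors of degree $n$ on $\C$. We write its points as $\sum a_r[z_r]$. The open subset of reduced divisors has fundamental group $\mathbb B_n$. It carries the local system $\cL_n$ with fibre $V^{\ot n}$ on which the standard generators act by $-c$. Let $\cF_n$ be the intermediate extension of $\cL_n[n]$ to $\Sym^n$. It inherits a $G$-grading and a $G$-action.

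\begin{theorem}[{\cite[\S3.3]{KS}}]\label{thm:KS}
$\mathbb H^{-i}(\Sym^n,\cF_n)\simeq\Tor_{i,n}$ in $\cC$.
\end{theorem}

The orientation of the plane plays no role here, because $c$ and $c^{-1}$ define the same algebra \cite[Lemma 1.11]{AHS}. The complex $\cF_n$ is constructible for the stratification by multiplicities, which is invariant under scaling. Hence its stalk cohomology at $n[0]$ is also $E_n$. Part (i) of the next lemma is the factorization property of \cite{KS}.

\begin{lemma}\label{lem:stalks}
\begin{enumerate}
\item[(i)] If $z_1,\dots,z_k$ are distinct, then the stalk cohomology of $\cF_n$ at $\sum a_r[z_r]$ is $E_{a_1}\ot\dots\ot E_{a_k}$. When the $z_r$ move along a braid, parallel transport is given by the braiding of the $E_{a_r}$.
\item[(ii)] $\omega$ is the identity on $E_n$.
\item[(iii)] $\cL_n$ has finite monodromy.
\end{enumerate}
\end{lemma}

\begin{proof}
(i). Take small discs $D_r$ around the $z_r$. On the neighbourhood $\prod_r\Sym^{a_r}(D_r)$, the complex $\cL_n[n]$ is the external product of the $\cL_{a_r}[a_r]$. Intermediate extension commutes with external products, which gives the stalk.

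When the points move, we translate the discs with them. The exchange of two neighbouring discs acts on $\cL_a[a]\boxtimes\cL_{a'}[a']$ by $\sum_gp_g\boxtimes g$, followed by the symmetry of $\boxtimes$. Here $p_g$ is the projection to degree $g$, and the symmetry accounts for the sign $(-1)^{aa'}$. Both $p_g$ and $g$ are endomorphisms of local systems. A morphism of intermediate extensions is determined on the open stratum. So the same formula holds for $\cF_a\boxtimes\cF_{a'}$, and for its stalks.

(ii). Parallel transport around the orbits of the unit circle is an automorphism of $\cF_n$. On the open stratum it is the full twist, which is $\omega$ by \eqref{fulltwist}. So it equals $\omega$ everywhere. At the fixed point $n[0]$ it is the identity.

(iii). The regular module of the Drinfeld double has a basis $(g,a)\in G\times G$, where $(g,a)$ has degree $g$ and $h\cdot(g,a)=(hgh^{-1},ha)$. The braid groups act on tensor powers of its multiples by permutations, and $V$ is a summand of such a multiple.
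\end{proof}

Let $\cG_n=I(\cF_n)$ and $P_n=(\Sym^n\setminus\{n[0]\})/\C^\times$. For $z\ne n[0]$, let $\cG_z$ be the stalk cohomology of $\cG_n$ at $z$, and let $\mu(z)\subset\C^\times$ be the stabilizer of $z$. Since $\omega$ is trivial on $\cG_n$, the finite group $\mu(z)$ acts on $\cG_z$ by parallel transport along arcs of the unit circle. We write $\int\cdot\,d\chi$ for the integral of a constructible function with respect to the Euler characteristic.

\begin{lemma}\label{lem:HL}
For $n\ge1$,
\[
W_n=\int_{P_n}\frac1{|\mu(z)|}\sum_{\zeta\in\mu(z)}\tr(\zeta\mid\cG_z)\,d\chi .
\]
\end{lemma}

\begin{proof}
Let $M=I(V^{\ot n})$ be the fibre of $I(\cL_n)$. Let $\Gamma$ be the image of $\mathbb B_n$ in $GL(M)\times\mathbb S_n$, which is finite by Lemma \ref{lem:stalks} (iii). Let $\pi:X\to\Sym^n$ be the normalization of $\Sym^n$ in the corresponding $\Gamma$-covering of the open stratum. Then $\cG_n=(\pi_*IC_X\ot M)^\Gamma$, so that
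\begin{equation}\label{IH}
I(\Tor_{i,n})\simeq(IH^{n-i}(X)\ot M)^\Gamma
\end{equation}
by Theorem \ref{thm:KS}.

The full twist is trivial in $\Gamma$. Hence the action of $\C^\times$ lifts to $X$ and commutes with $\Gamma$. Moreover $\pi$ factors through a finite equivariant map $X\to\C^n$, where $\C^n$ is the space of ordered $n$-tuples. Thus $X$ is a cone over a projective variety $Y$ of dimension $n-1$, finite over $\mathbb P^{n-1}$, and $\C^\times$ acts freely outside the vertex. Let $\eta$ be the class of the pullback of $\cO(1)$ to $Y$; it is ample and $\Gamma$-invariant.

By the hard Lefschetz theorem \cite{BBD} and the Gysin sequence, $IH^k(X)$ is the primitive part of $IH^k(Y)$ for $k\le n-1$, and is zero for $k\geq n$; see also \cite{dCM}. A primitive class of degree $n-i$ generates an $\eta$-string of length $i$. Therefore \eqref{IH} gives
\[
W_n=\sum_k(-1)^{k+n}\dim\,(IH^k(Y)\ot M)^\Gamma .
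\]
This is the Euler characteristic of $P_n=Y/\Gamma$ with coefficients in the complex $(\bar\pi_*IC_Y[1]\ot M)^\Gamma$, where $\bar\pi:Y\to P_n$ is the quotient map. So it is the integral of the Euler characteristics of the stalks of this complex. The fibre of $\bar\pi$ over the class of $z$ is the quotient of $\pi^{-1}(z)$ by the free action of $\mu(z)$. Hence the stalk at this class is $(\cG_z)^{\mu(z)}$, and the lemma follows.
\end{proof}

\subsection{Traces of rotations}

Let $\zeta=e^{2\pi ik/m}$, with $0\le k<m$ and $\gcd(k,m)=1$. Let $\mu_m$ be the group of $m$-th roots of unity. Rotating $\mu_m\cup\{0\}$ through the angle $2\pi k/m$ defines a braid $\beta_\zeta\in\mathbb B_{m+1}$, in which we take $0$ as the last strand. It permutes the first $m$ strands in a single cycle. For $0\le l<m$ put $\epsilon_l=\lfloor(l+k)/m\rfloor$. For graded objects $E,E'$ define
\begin{gather*}
\Phi_\zeta=\beta_\zeta\circ(\omega^{\epsilon_0}\ot\dots\ot\omega^{\epsilon_{m-1}}\ot\id),\\
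\nu_\zeta(E,E')=\tr\big(\Phi_\zeta\mid I(E^{\ot m}\ot E')\big).
\end{gather*}
We give $K$ the norm $\|\sum a_S[S]\|=\sum|a_S|\dim S$, with $S$ running over the simple objects.

\begin{lemma}\label{lem:nu}
The function $\nu_\zeta$ induces a bilinear form on $K$. One has $\nu_1(a,b)=\lambda(ab)$ and
\begin{equation}\label{bound}
|\nu_\zeta(a,b)|\le|G|\,\|a\|\,\|b\|\qquad\text{for all }\zeta .
\end{equation}
\end{lemma}

\begin{proof}
Additivity in $E'$ is clear. If $E=A\oplus B$, then $\Phi_\zeta$ permutes the $2^m$ summands of $E^{\ot m}\ot E'$, and only $A^{\ot m}\ot E'$ and $B^{\ot m}\ot E'$ are stable. This gives additivity in $E$. Shifting the degree of a homogeneous $E$ by one multiplies $\nu_\zeta$ by $(-1)^m(-1)^{m-1}=-1$. Hence $\nu_\zeta$ is defined on $K$. The formula for $\nu_1$ is immediate.

It suffices to prove \eqref{bound} for $E,E'\in\cC$. Then $\nu_\zeta(E,E')$ is the average over $h\in G$ of the traces of $h\Phi_\zeta$ on
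\[
\bigoplus_{g_1\cdots g_mg_0=1}E_{g_1}\ot\dots\ot E_{g_m}\ot E'_{g_0}.
\]
The summands correspond to the homomorphisms $\Pi\to G$, where $\Pi$ is the fundamental group of $\mathbb P^1\setminus(\mu_m\cup\{0\})$ based at $\infty$. The operator $\Phi_\zeta$ permutes them through the action of the rotation on $\Pi$, and $h$ permutes them by conjugation. Now $\Pi$ is free on $m$ radial loops around the points of $\mu_m$, and the rotation permutes these loops transitively. So a homomorphism fixed by $h\Phi_\zeta$ is determined by its value on one loop. Thus at most $|G|$ summands are stable.

On a stable summand, $h\Phi_\zeta$ is a tensor product of elements of $G$, composed with a cyclic permutation of the first $m$ factors. Its trace there is $\tr(h'\mid E_{g_1})\tr(h''\mid E'_{g_0})$ for some $h',h''\in G$. This has absolute value at most $\dim E\dim E'$.
\end{proof}

\subsection{The formula}

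\begin{mlemma}\label{main}
In $\C[[t]]$ one has
\begin{equation}\label{formula}
W(t)=\sum_{m\ge1}\frac1m\ \sum_{\zeta\text{ of order }m}\nu_\zeta\big(\log T(t^m),\,T(t)\big).
\end{equation}
\end{mlemma}

\begin{proof}
Fix $\zeta=e^{2\pi ik/m}$ of order $m$. We compute its contribution to the integral in Lemma \ref{lem:HL}. A divisor $z\ne n[0]$ fixed by $\zeta$ has the form
\begin{equation}\label{divisor}
z=b[0]+\sum_{r=1}^ja_r\sum_{v^m=u_r}[v],\qquad n=b+m(a_1+\dots+a_j),
\end{equation}
where $j\ge1$, $b\ge0$, $a_r\ge1$, and $u_1,\dots,u_j\in\C^\times$ are distinct. Let $Z_j$ be the space of such tuples $(u_1,\dots,u_j)$ modulo $\C^\times$. It is connected, and $\chi(Z_j)=(-1)^{j-1}(j-1)!$.

For fixed $j$, formula \eqref{divisor} maps a disjoint union of copies of $Z_j$, indexed by $(a_1,\dots,a_j,b)$, to $P_n$. The fibre over the class of $z$ is the set of orderings of its $j$ non-zero $\mu_m$-orbits, modulo the free action of $\mu(z)/\mu_m$. It has $m\,j!/|\mu(z)|$ elements. On each copy of $Z_j$ the trace of $\zeta$ on $\cG_z$ is locally constant, hence constant; call it $\tau(a_1,\dots,a_j,b)$. So the contribution of $\zeta$ to $W_n$ is
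\begin{equation}\label{contribution}
\frac1m\sum_{j\ge1}\frac{(-1)^{j-1}}{j}\sum_{a_1,\dots,a_j,b}\tau(a_1,\dots,a_j,b).
\end{equation}

To compute $\tau$, take all $u_r$ close to $1$. The non-zero points of $z$ then form $m$ small clusters. We identify the cluster near $e^{2\pi il/m}$, $0\le l<m$, with the cluster near $1$ by turning it back through the angle $2\pi l/m$. By Lemma \ref{lem:stalks} (i),
\[
\cG_z=I(E^{\ot m}\ot E_b),\qquad E=E_{a_1}\ot\dots\ot E_{a_j}.
\]
During the rotation the clusters and the origin trace the braid $\beta_\zeta$. Relative to our identifications, the $l$-th cluster makes in addition $\epsilon_l$ full turns. A full turn acts on $E$ as $\omega_E$, by \eqref{fulltwist} and Lemma \ref{lem:stalks} (ii). Thus $\zeta$ acts on $\cG_z$ as $\Phi_\zeta$, and
\[
\tau(a_1,\dots,a_j,b)=\nu_\zeta([E_{a_1}]\cdots[E_{a_j}],[E_b]).
\]
Multiply \eqref{contribution} by $t^n$ and sum over $n$. By bilinearity the result is
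\[
\frac1m\,\nu_\zeta\Big(\sum_{j\ge1}\frac{(-1)^{j-1}}j\big(T(t^m)-1\big)^j,\ T(t)\Big),
\]
which is the term of \eqref{formula} belonging to $\zeta$.
\end{proof}

\begin{remark}
For the trivial module $V=\C$ one has $T=1-t$ and $W=-t$. Then \eqref{formula} is the classical identity $\sum_m\frac{\varphi(m)}m\log(1-t^m)=-t/(1-t)$.
\end{remark}

\begin{prop}\label{prop:growth}
If $\Tor^{\B(V)}_\bullet(\C,\C)$ is finite-dimensional, then $\GK\B(V)<\infty$.
\end{prop}

\begin{proof}
By hypothesis $T$ and $W$ are polynomials. Put $T_\psi=\psi(T)$ for each algebra map $\psi:K\to\C$. We claim that no $T_\psi$ vanishes in the open unit disc. Otherwise let $t_0$ be a zero of $\prod_\psi T_\psi$ of least absolute value $r$, so that $0<r<1$.

The series $\log T(t)$ converges for $|t|<r$ and has no constant term. Let $s<\sqrt r$. Then there is a constant $C$ with $\|\log T(t^m)\|\le Cs^m$ whenever $|t|\le s$ and $m\ge2$. By \eqref{bound}, the terms with $m\ge2$ in \eqref{formula} add up to a holomorphic function on $|t|<\sqrt r$. Hence the term with $m=1$ extends holomorphically to this disc, which contains $t_0$.

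By \eqref{weights}, this term is $\sum_\psi w_\psi T_\psi\log T_\psi$. Let $e_\psi\ge0$ be the order of $T_\psi$ at $t_0$. Near $t_0$ the term differs by a holomorphic function from
\[
f(t)\log(1-t/t_0),\qquad\text{where } f=\sum_\psi w_\psi e_\psi T_\psi .
\]
The logarithm is not meromorphic at $t_0$, so the polynomial $f$ must be zero. But $f(0)=\sum_\psi w_\psi e_\psi>0$. This contradiction proves the claim.

By \eqref{inverse}, the Hilbert series of $\B(V)$ is $1/T_{\dim}$. It is rational and has no pole in the open unit disc, so its coefficients are polynomially bounded.
\end{proof}

\section{Regular Nichols algebras}\label{sec:appl}

\subsection{Finite groups}

\begin{proof}[Proof of Theorem \ref{thm:finite}]
A quantum affine space is noetherian and regular, so (d) implies (a) and (b). Under either (a) or (b), the trivial module has a finite resolution by finitely generated free modules, and (c) follows.

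Assume (c). Then $\Tor^{\B(V)}_\bullet(\C,\C)$ is finite-dimensional. Hence $\B(V)$ has finite global dimension, and $\GK\B(V)<\infty$ by Proposition \ref{prop:growth}. Since $\theta_V$ has finite order, Lemma \ref{lem:R} gives $\theta_V=\id$. By Proposition \ref{prop:central} (i), $\supp V$ generates a finite abelian group. So $V$ is of diagonal type with all $q_{ii}=1$. Finally $q_{ij}q_{ji}=1$ by Proposition \ref{prop:central} (ii).
\end{proof}

\begin{cor}
Let $X$ be a subset of a finite group which is stable under conjugation and contains two non-commuting elements. Let $V=\C X$ with $c(g\ot h)=ghg^{-1}\ot g$. Then $\GK\B(V)=\infty$, and the cohomology ring of $\B(V)$ is infinite-dimensional.
\end{cor}

\begin{proof}
Here $\theta_V=\id$. Apply Proposition \ref{prop:central} (i) and Proposition \ref{prop:growth}.
\end{proof}

\subsection{Arbitrary groups}

\begin{proof}[Proof of Theorem \ref{thm:general}]
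Clearly (a) implies (b), and each of (b), (c) implies (d) by Lemma \ref{lem:R}. Assume (d), and replace $G$ by the subgroup generated by $\supp V$. We show that $G$ is abelian and that $\B(V)$ is a noetherian regular domain.

\emph{Step 1.} Let $U=\gr V$ and $R=\gr\B(V)$ be as in (F1). Then $U$ is semisimple, satisfies \eqref{R}, and has the same support as $V$. Also $\GK\B(U)<\infty$, since $\B(U)$ is a quotient of $R$. By Proposition \ref{prop:central} (i), $G$ is abelian. Hence $U$ is a sum of one-dimensional Yetter--Drinfeld modules $\C x_i$.

Let $\mathbb I_0$ be the set of indices with $q_{ii}=1$, and let $\mathbb I_1$ be its complement. Write $U=U_0\oplus U_1$ accordingly. By Proposition \ref{prop:central} (ii),
\begin{equation}\label{isolated}
q_{ij}q_{ji}=1\qquad\text{for } i\in\mathbb I_0\text{ and all } j.
\end{equation}
By Theorem \ref{thm:known} (ii), $U_1$ is of generic finite Cartan type. Let $(a_{ij})$ be its Cartan matrix.

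\emph{Step 2.} Let $0\neq u\in\cP(R)$ be the image of an element of the tensor algebra of $U$ of multidegree $(n_i)$, with $\sum n_i\ge2$. We claim that $n_i=0$ for all $i\in\mathbb I_1$.

The module $U\oplus\C u$ is of diagonal type, and $\GK\B(U\oplus\C u)<\infty$ by (F2). For $i\in\mathbb I_1$, the double braiding acts on $x_i\ot u$ by $q_{ii}^{k_i}$, where $k_i=\sum_{j\in\mathbb I_1}a_{ij}n_j$. Theorem \ref{thm:known} (i) gives $k_i\le0$. The inverse of a Cartan matrix of finite type has non-negative entries, so $n_i\le0$ for $i\in\mathbb I_1$, as claimed.

It follows that the relations of $\B(U_1)$ hold in $R$. Indeed, a multihomogeneous relation of least degree with non-zero image would be primitive. Likewise, for $i\in\mathbb I_0$ and $j\in\mathbb I_1$ the element $x_ix_j-q_{ij}x_jx_i$ is primitive by \eqref{isolated}, hence zero.

\emph{Step 3.} Let $R_0\subset R$ be the subalgebra generated by $U_0$, and let $P=\cP(R_0)$. By \eqref{isolated}, $P$ is of diagonal type with braiding matrix as in \eqref{qas}, and $c^2=\id$ on $P\ot U_1$. In particular $P$ is closed under braided commutators.

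Apply (F2) to $U'=P\oplus U_1$. In $\gr R$ the relations of $\B(U_1)$ hold, and the braided commutators of $P$ with $U'$ vanish. These relations define $\B(U')$, the braided tensor product of $\B(P)$ and $\B(U_1)$. Thus $\gr R=\B(U')$. Since $R$ has polynomial growth, $P$ is finite-dimensional.

So $\B(U')$ is obtained from $\B(U_1)$ by finitely many Ore extensions by graded automorphisms. By Theorem \ref{thm:known} (iii) it is a noetherian regular domain. By Subsection \ref{ss:regular} the same holds for $R$, and then for $\B(V)$.
\end{proof}

\begin{cor}\label{cor:list}
Let $V$ be a finite-dimensional semisimple Yetter--Drinfeld module over any group. Then $\B(V)$ is AS-regular if and only if $V=U_0\oplus U_1$ as a braided vector space of diagonal type, where $U_0$ satisfies \eqref{qas}, $U_1$ is of generic finite Cartan type, and $c^2=\id$ on $U_0\ot U_1$.
\end{cor}

\begin{proof}
The subgroup generated by $\supp V$ is normal, and $V$ remains semisimple over it by Clifford's argument. So if $\B(V)$ is AS-regular, then $V\simeq U$ in Step 1 above, which gives the decomposition. Conversely, for such $V$ the algebra $\B(V)$ is an iterated Ore extension of $\B(U_1)$ by graded automorphisms, hence AS-regular.
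\end{proof}

\end{document}
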